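# Uniqueness and Hölder stability for the 2-D Kelvin–Helmholtz problem with piecewise Lipschitz velocity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uniqueness is proved for the ill-posed Cauchy problem for vortex sheets of the 2-D incompressible Euler equations. The velocity is only assumed to be Lipschitz on each side of the sheet, and no analyticity is used. The sheet is a finite union of chord-arc curves. Its strength may vanish and change sign, and the surrounding fluid may carry bounded vorticity up to the sheet. The proof reduces the problem to two integro-differential inequalities, which are treated with a Carleman weight in time. Hölder dependence on the initial data is also obtained for solutions that obey an a priori Lipschitz bound.

## 1. Introduction

When two streams of a fluid slide past each other, the thin layer between them is idealized as a vortex sheet, i.e. a curve across which the tangential velocity jumps. Such sheets are the basic inviscid model of wakes, jets and mixing layers. They are subject to the Kelvin–Helmholtz instability: a small disturbance with wave number $k$ grows at a rate proportional to $|k|$. As a result, their Cauchy problem is ill-posed in Sobolev spaces [4, 10].

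An ill-posed evolution may still be deterministic. This leads to the question: *Can one initial state develop into two different vortex sheets?* The energy method does not answer it, because of the instability. Neither does Holmgren's theorem, which is false for nonlinear systems [18]. To the best of our knowledge, the question has been open even for potential flows with $C^\infty$ sheets.

We show that, in two dimensions, this cannot happen as long as the velocity is Lipschitz on each side of the sheet. This class is the natural counterpart of the classical uniqueness class for flows without sheets. There is no smallness or sign condition on the strength of the sheet, and no regularity condition on the surrounding vorticity beyond boundedness. Both closed and periodic sheets are covered.

The proof compares two solutions in Lagrangian variables. The difference of the two sheets satisfies an evolution equation with a first order singular integral operator $A(t)$. Two elements are new.

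1. Conservation of circulation forces $A(t)$ to be symmetric up to a bounded operator, and to dominate its own time derivative. This remains true where the strength vanishes and $A(t)$ ceases to be elliptic.
2. The interaction of the sheet with merely bounded vorticity costs only the square root of a logarithm. This is exactly the loss which a Carleman estimate can absorb.

Earlier work on vortex sheets falls into two groups. In the first, the flow is potential near the sheet, and the sheet obeys the Birkhoff–Rott equation; see the survey [2]. Sulem, Sulem, Bardos and Frisch [21] proved local existence and uniqueness in the analytic class. Duchon and Robert [9] and Caflisch and Orellana [4] constructed solutions near the flat sheet whose initial data are not analytic. Closest to our subject are the regularity theorems of Lebeau [13], Kamotski and Lebeau [12] and Wu [23]. They show that a sufficiently regular sheet, whose strength is bounded away from zero, is analytic at interior times. These theorems do not apply at the initial time, where two solutions might branch. Nor do they apply at zeros of the strength, or when rough vorticity touches the sheet.

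The second group concerns weak solutions. Yudovich's uniqueness theorem [24] requires bounded vorticity and therefore excludes sheets. Delort [8] proved existence for sheets of one sign. Székelyhidi [22] and Mengual and Székelyhidi [17] showed that smooth vortex sheet data have infinitely many admissible weak solutions, in which the sheet opens into a turbulent zone. Hence a uniqueness theorem has to restrict the class of solutions. Numerical evidence indicates non-uniqueness even among sheets when the initial strength is not Lipschitz [15, 20].

Our Carleman estimate is a variant of the abstract estimates of Lions and Malgrange [14] and Agmon and Nirenberg [1]. The use of a Carleman weight to absorb a Volterra integral goes back to Bukhgeim and Klibanov [3]. Balancing a logarithmic loss against a small remainder is an idea familiar from [24].

Section 2 formulates the problem and collects the facts about Cauchy integrals that we need. Section 3 contains the Carleman estimate and the inequalities for the difference of two solutions. They are combined in section 4. Uniqueness and stability are proved in section 5, and section 6 describes the limits of the result.

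## 2. Problem statement

### 2.1. Statement of the Cauchy problem

We identify $\mathbb R^2$ with $\mathbb C$ and write $x=x_1+ix_2$, $\partial=(\partial_1-i\partial_2)/2$, $\bar\partial=(\partial_1+i\partial_2)/2$. The area element is $dx$, and $B_R=\{|x|<R\}$. The Euler equations are
$$
u_t+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0. \tag{2.1}
$$
A closed *chord-arc curve* is a bi-Lipschitz image of a circle.

**Definition 2.1.** A distributional solution $u$ of (2.1) is a *piecewise Lipschitz solution* on $[0,T]$ if the following holds for some $L,R>0$.

(a) For each $t$, the plane is the disjoint union of a bounded open set $\Omega^+(t)$, an open set $\Omega^-(t)$ and their common boundary $\Sigma(t)$. The set $\Sigma(0)$ is a finite union of disjoint closed chord-arc curves.

(b) $u=u^\pm$ in $\Omega^\pm(t)$, where $u^\pm$ are continuous on $\mathbb C\times[0,T]$, bounded by $L$, and $L$-Lipschitz in $x$.

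(c) The flow $X^\pm_t$ of $u^\pm$ maps $\Omega^\pm(0)$ onto $\Omega^\pm(t)$.

(d) $\Sigma(t)$ and the support of $\operatorname{curl}u(\cdot,t)$ lie in $B_R$, and $u(x,t)\to0$ as $|x|\to\infty$.

Condition (c) says that the fluid does not cross the sheet. The jump $u^+-u^-$ may vanish on any part of $\Sigma(t)$.

**Cauchy Problem.** *Given $\Sigma(0)$ and $u(\cdot,0)$, find a piecewise Lipschitz solution on $[0,T]$.*

### 2.2. Some properties of solutions

Put $u^\circ=(u^++u^-)/2$, and let $q,q^\pm,q^\circ$ be the complex conjugates of $u,u^\pm,u^\circ$. Let $\omega$ be the bounded function equal to $\operatorname{curl}u$ off the sheet.

Fix a finite union $\Gamma\subset\mathbb C$ of disjoint closed chord-arc curves, with arc length $\alpha$. A prime denotes $\partial_\alpha$, and $\|\cdot\|$ is the norm of $L^2(\Gamma)$. Let $z(\cdot,0)$ map $\Gamma$ onto $\Sigma(0)$, changing distances by at most a factor 2 and leaving $\Omega^+(0)$ on the left. Define $z$ and the velocity jump $j$ by
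$$
z_t=u^\circ(z,t),\qquad j(\alpha,t)=(q^--q^+)(z(\alpha,t),t). \tag{2.2}
$$
Throughout, $C$ stands for positive constants which depend only on $\Gamma,L,R,T$. By (b), the maps $z(\cdot,t)$ are uniformly bi-Lipschitz, and
$$
|z_t'|+|j'|\le C,\qquad |z'(\alpha,t)-z'(\alpha,s)|\le C|t-s|. \tag{2.3}
$$

Parts 1 and 2 of the next lemma are classical for smooth sheets; see [2, 16]. We prove them at our level of regularity.

**Lemma 2.1.**

1. *$z(\cdot,t)$ maps $\Gamma$ onto $\Sigma(t)$.*
2. *The function $\omega$ is transported by $X_t^\pm$ in $\Omega^\pm(t)$. The function $\gamma=jz'$ is real and independent of $t$.*
3. *$|j(\alpha,t)-j(\alpha,s)|\le C|t-s|\,|j(\alpha,s)|$. On each arc where $j\neq0$, the function $\gamma$ has a.e. one sign.*

**Proof.** 1. Both flows $X_t^\pm$ carry the sheet into itself. Let $x(t)$ be a trajectory of $u^\circ$, let $\sigma(t)=\operatorname{dist}(x(t),\Sigma(t))$, and let $y\in\Sigma(t)$ be a nearest point. Move $y$ with $u^+$ for time $s/2$, and then with $u^-$ for time $s/2$. This gives a point $y+su^\circ(y,t)+o(s)$ of $\Sigma(t+s)$. Hence $\sigma(t+s)\le(1+L|s|)\sigma(t)+o(s)$ for both signs of $s$. By Gronwall's inequality, $\sigma\equiv0$ if $\sigma$ vanishes once.

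2\. We have $\bar\partial q=-\frac i2\operatorname{curl}u$. By Green's formula, the singular part of $\bar\partial q$ is the measure $\frac i2(q^+-q^-)\,dz$ on $\Sigma(t)$. Thus $\operatorname{curl}u=\omega+\nu$, where $\nu=(q^--q^+)\,dz$ is a real measure. Since $(q^+)^2-(q^-)^2=2q^\circ(q^+-q^-)$, the same formula gives
$$
\bar\partial(q^2)=-i(q\omega+q^\circ\nu).
$$
The curl of (2.1) is $\partial_t\operatorname{curl}u=2\operatorname{Im}\bar\partial^2(q^2)$. Therefore
$$
\partial_t(\omega+\nu)+\operatorname{div}(u\omega+u^\circ\nu)=0. \tag{2.4}
$$
Off the sheet, (2.4) shows that $\omega$ is transported by the flows $X_t^\pm$, which preserve area there. By (c), it follows that $\omega_t+\operatorname{div}(u\omega)=0$ in the whole plane. Subtracting, we get $\nu_t+\operatorname{div}(u^\circ\nu)=0$. The field $u^\circ$ is Lipschitz and $\nu$ is weakly continuous in $t$. So $\nu$ is the push-forward of its initial value by the flow of $u^\circ$. This means that $jz'$ does not depend on $t$.

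3\. The inequality follows from $j=\gamma/z'$ and (2.3). Let $\Theta$ be a primitive of $\gamma$ near a point where $j\ne0$. Since $z'=\gamma/j$ and $1/j$ is Lipschitz there,
$$
z(\beta)-z(\alpha)=\frac{\Theta(\beta)-\Theta(\alpha)}{j(\alpha)}+O(|\beta-\alpha|^2).
$$
As $z$ is bi-Lipschitz, the real function $\Theta$ is locally injective. Hence it is monotone on the arc. $\square$

### 2.3. Some properties of Cauchy integrals

Fix $t$, and let $d(x)=\operatorname{dist}(x,\Sigma(t))$. For $g\in L^2(\Gamma)$ and a Lipschitz function $m$ on $\Gamma$, set
$$
Sg(\alpha)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_\Gamma\frac{g(\beta)\,d\beta}{z(\beta)-z(\alpha)},\qquad
S_mg(\alpha)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_\Gamma\frac{m(\beta)-m(\alpha)}{(z(\beta)-z(\alpha))^2}\,g(\beta)\,d\beta .
$$
Principal values are taken by deleting an arc centered at $\alpha$. For $x\notin\Sigma(t)$ and for functions $\psi$ in the plane, set
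$$
\mathcal Kg(x)=\frac1{2\pi i}\int_\Gamma\frac{g(\beta)\,d\beta}{z(\beta)-x},\qquad
\mathcal T\psi=\frac1{\pi x}*\psi,\qquad \mathcal B\psi=\partial\mathcal T\psi .
$$
Thus $\bar\partial\mathcal T\psi=\psi$, and $\mathcal B$ is the Beurling transform, an isometry of $L^2(\mathbb C)$. We use four known results.

**(F1)** The principal values exist a.e. The operators $S$ and $S_m$, and their maximal truncations, are bounded in $L^2(\Gamma)$, with norms at most $C$ and $C\operatorname{Lip}(m)$ respectively [5, 6].

**(F2)** The nontangential maximal function of $\mathcal Kg$ has norm at most $C\|g\|$. The nontangential limits from $\Omega^\pm$ equal $\frac12Sg\pm g/(2z')$ a.e. Also, $S(z'Sg)=g/z'$, and hence $\|g\|\le C\|Sg\|$ [6, 11].

**(F3)** The square function estimate $\int_{\mathbb C}|\partial\mathcal Kg|^2\,d(x)\,dx\le C\|g\|^2$ holds [11], [7, Part I].

**(F4)** The norm of $\mathcal B$ in $L^2(\rho\,dx)$ is at most an absolute constant times $[\rho]_{A_2}$ [19]. Here $[\rho]_{A_2}$ is the supremum, over discs, of the product of the averages of $\rho$ and $1/\rho$.

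**Lemma 2.2.** *For $f,g\in H^1(\Gamma)$ and Lipschitz $m$,*
$$
\|S(mf')-mS(f')\|\le C\operatorname{Lip}(m)\|f\|, \tag{2.5}
$$
$$
\int_\Gamma S(f')\,g\,z'\,d\alpha=\int_\Gamma S(g')\,f\,z'\,d\alpha. \tag{2.6}
$$

**Proof.** Integration by parts gives
$$
S(mf')-mS(f')=S_m(z'f)-S(m'f).
$$
Indeed, the two boundary terms cancel in the limit at each point where $m$ and $z$ are differentiable. Now (F1) implies (2.5).

Taking $f=1$, we see that $S(m')=S_m(z')$. For Lipschitz $f,g$, insert $S(f')=S_f(z')$ into the left side of (2.6) and symmetrize the truncated integrals. By (F1) we may pass to the limit, which equals
$$
-\frac1{2\pi i}\iint\frac{(f(\beta)-f(\alpha))(g(\beta)-g(\alpha))}{(z(\beta)-z(\alpha))^2}\,z'(\alpha)z'(\beta)\,d\alpha\,d\beta .
$$
This is symmetric in $f$ and $g$. The general case follows by density. $\square$

For $h\ge0$ define
$$
\rho_h=\min(d,1)+h,\qquad \|f\|_h^2=\int_{\mathbb C}|f|^2\rho_h\,dx .
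$$

**Lemma 2.3.** *Let $0<h\le e^{-1}$ and $\ell=\ln(1/h)$. Let $\psi$ be bounded, with $\psi=O(|x|^{-3})$ at infinity. Then*
$$
\|(\mathcal T\psi)\circ z\|\le C\sqrt\ell\,\|(1+|x|)\psi\|_h,\qquad \|\mathcal B\psi\|_h\le C\ell\,\|\psi\|_h. \tag{2.7}
$$

**Proof.** Let $G$ be the nontangential maximal function of $\mathcal Kg$. If $d(x)\le1$, then $|\mathcal Kg(x)|\le G(\alpha)$ on the set $\{\alpha:|z(\alpha)-x|\le2d(x)\}$, whose length is at least $d(x)/C$. By Fubini's theorem,
$$
\int_{\{d<s\}}|\mathcal Kg|^2dx\le Cs\|g\|^2,\qquad 0<s\le1 .
$$
Split $\{d<1\}$ into $\{d<h\}$ and at most $C\ell$ dyadic layers. On $\{d\ge1\}$ use $|\mathcal Kg|\le C\|g\|/(1+|x|)$. We obtain
$$
\int_{\mathbb C}\frac{|\mathcal Kg|^2}{(1+|x|)^2\rho_h}\,dx\le C\ell\|g\|^2 .
$$
Since $\int_\Gamma g\,(\mathcal T\psi)\circ z\,d\alpha=2i\int\psi\,\mathcal Kg\,dx$, the first estimate follows by duality.

For the second, it suffices by (F4) to show that $[\rho_h]_{A_2}\le C\ell$. Let $D$ be a disc of radius $r$. The function $\rho_h$ is 1-Lipschitz. If $\inf_D\rho_h\ge r$, then $\sup_D\rho_h\le3\inf_D\rho_h$. Otherwise $\rho_h\le3\min(r,1)$ on $D$. The chord-arc property gives $|D\cap\{d<s\}|\le Crs$ for $s\le1$. So, by the same splitting, the average of $1/\rho_h$ over $D$ is at most $C(\ell/r+1)$. In both cases the product of the averages is at most $C\ell$. $\square$

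## 3. The Carleman Estimate and the Integro-Differential Inequalities

We regard $L^2(\Gamma)$ as a real Hilbert space with the scalar products
$$
\langle f,g\rangle_t=\operatorname{Re}\int_\Gamma f\,\bar g\,|z'(\alpha,t)|\,d\alpha .
$$
The corresponding norms $|\cdot|_t$ are uniformly equivalent to $\|\cdot\|$. By (2.3), these scalar products are Lipschitz in $t$. Consider bounded real-linear operators $A(t):H^1(\Gamma)\to L^2(\Gamma)$ such that
$$
|\langle A(t)f,g\rangle_t-\langle f,A(t)g\rangle_t|\le C\|f\|\,\|g\|, \tag{3.1}
$$
$$
\|(A(t)-A(s))f\|\le C|t-s|\,\|A(s)f\|. \tag{3.2}
$$
On an interval $I=[t_0,t_0+\tau]\subset[0,T]$ introduce the weight and the weighted norm
$$
\varphi(t)=\lambda\Big(2-\frac{t-t_0}{\tau}\Big)^2,\qquad [\![f]\!]^2=\int_I\|f(t)\|^2e^{2\varphi(t)}dt .
$$
For scalar functions of $t$, we replace $\|\cdot\|$ by the absolute value.

**Lemma 3.1** (Carleman estimate). *Assume (3.1) and (3.2). There is $\tau_0\in(0,1]$, depending only on the constants $C$, such that for $\tau\le\tau_0$, $\lambda\ge1$ and every Lipschitz map $w:I\to H^1(\Gamma)$,*
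$$
\frac\lambda{\tau^2}[\![w]\!]^2+\frac1\lambda[\![Aw]\!]^2\le C[\![w_t-Aw]\!]^2+C\sum_{t\in\partial I}e^{2\varphi}\Big(\frac\lambda\tau\|w\|^2+\|Aw\|\,\|w\|\Big). \tag{3.3}
$$

**Proof.** Put $V=e^\varphi w$, $\mu=-\varphi_t$ and $P=\mu-A$. Then
$$
e^\varphi(w_t-Aw)=V_t+PV,\qquad \frac{2\lambda}\tau\le\mu\le\frac{4\lambda}\tau,\qquad \mu_t=-\frac{2\lambda}{\tau^2}.
$$
The function $N(t)=\langle PV,V\rangle_t$ is Lipschitz. By (3.2) and the Lipschitz dependence of the scalar product, for a.e. $t$,
$$
N_t=\mu_t|V|_t^2+\langle PV_t,V\rangle_t+\langle PV,V_t\rangle_t+O\big((\|AV\|+\|PV\|)\|V\|\big).
$$
By (3.1), $\langle PV_t,V\rangle_t=\langle PV,V_t\rangle_t+O(\|V_t\|\|V\|)$. Also, $\|AV\|\le\|PV\|+\mu\|V\|$. Hence
$$
\begin{aligned}
|V_t+PV|_t^2&\ge|V_t|_t^2+|PV|_t^2+N_t+\frac{2\lambda}{\tau^2}|V|_t^2-C|V|_t\big(|V_t|_t+|PV|_t+\mu|V|_t\big)\\
&\ge\frac12|PV|_t^2+N_t+\Big(\frac{2\lambda}{\tau^2}-\frac{C\lambda}\tau-C\Big)|V|_t^2 .
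\end{aligned}
$$
For small $\tau$, the last bracket is at least $\lambda/\tau^2$. Moreover,
$$
\lambda^{-1}\|AV\|^2\le2\|PV\|^2+32\lambda\tau^{-2}\|V\|^2 .
$$
Integration over $I$ gives (3.3). $\square$

Since $\varphi(t)-\varphi(s)\le-2\lambda(t-s)/\tau$ for $s\le t$, Young's convolution inequality also yields
$$
\Big[\!\!\Big[\int_{t_0}^tf(s)\,ds\Big]\!\!\Big]\le\frac\tau{2\lambda}[\![f]\!]. \tag{3.4}
$$

### 3.1. The difference of two solutions

Let $u_1,u_2$ be piecewise Lipschitz solutions with the same $L,R,T$. The index $k=1,2$ marks the objects belonging to $u_k$. Let $\Psi$ be a Lipschitz homeomorphism of the plane which is the identity outside $B_R$ and maps $\Omega_2^\pm(0)$ onto $\Omega_1^\pm(0)$. We measure the distance between the initial data by
$$
\delta=\|\Psi-\mathrm{id}\|_{W^{1,\infty}(\mathbb C)}+\sum_\pm\|u_1^\pm(\Psi(\cdot),0)-u_2^\pm(\cdot,0)\|_{W^{1,\infty}(\Omega_2^\pm(0))}, \tag{3.5}
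$$
and assume that $\delta\le1/2$. For equal data we take $\Psi=\mathrm{id}$, and then $\delta=0$.

Choose $\Gamma=\Sigma_2(0)$, $z_2(\cdot,0)=\mathrm{id}$ and $z_1(\cdot,0)=\Psi$. From now on $z=z_2$. Thus $d$, the operators of section 2.3 and the scalar products all refer to the second sheet. The bi-Lipschitz maps
$$
\Phi^\pm=X_{1,t}^\pm\circ\Psi\circ(X_{2,t}^\pm)^{-1}
$$
take $\Omega_2^\pm(t)$ onto $\Omega_1^\pm(t)$. Define
$$
w=z_1-z_2,\qquad W^\pm=\Phi^\pm-\mathrm{id},\qquad Y^\pm=q_1^\pm\circ\Phi^\pm-q_2^\pm . \tag{3.6}
$$
Let $\Phi,W,Y$ equal $\Phi^\pm,W^\pm,Y^\pm$ in $\Omega_2^\pm(t)$. Their gradients are always taken off the sheet. By (3.5) and Lemma 2.1,
$$
|\gamma_1-\gamma_2|\le C\delta,\qquad |\omega_1\circ\Phi-\omega_2|\le C\delta. \tag{3.7}
$$
The functions $q_k$ are holomorphic outside $B_R$ and vanish at infinity. Hence $|\nabla q_k|\le C(1+|x|)^{-2}$ off the sheets, and consequently
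$$
|w|+|w'|+|W|\le C,\qquad |\nabla W|+|\nabla Y|\le C(1+|x|)^{-2}. \tag{3.8}
$$
By (2.3), $w$ is a Lipschitz map from $[0,T]$ to $H^1(\Gamma)$.

### 3.2. The operator $A(t)$

Fix a constant $K\le C$ with $K^{-1/2}\le|z_k'|\le K^{1/2}$. Set
$$
b=\frac{j_1}{|j_1|}\min(|j_1|,K|j_2|),\qquad A(t)f=\tfrac12\,\overline{S(bf')}, \tag{3.9}
$$
where $b=0$ if $j_1=0$. Since $j_k=\gamma_k/z_k'$, we have by (3.7)
$$
|j_1-b|=(|j_1|-K|j_2|)_+\le K^{1/2}|\gamma_1-\gamma_2|\le C\delta. \tag{3.10}
$$
In particular, $b=j_1$ for equal data. By (F1) and (F2),
$$
C^{-1}\|bf'\|\le\|Af\|\le C\|bf'\|. \tag{3.11}
$$

**Lemma 3.2.** *The operators (3.9) satisfy (3.1) and (3.2).*

**Proof.** The number $b$ is the point nearest to $j_1$ in the closed disc of radius $K|j_2|$ centered at 0. Hence $b$ is Lipschitz on $\Gamma$, and $|b|\le K|j_2|$.

We claim that $M=b|z'|/z'$ is also Lipschitz, although $z'$ is only measurable. By Lemma 2.1, on each component of $\{j_2\ne0\}$ we have $M=\pm bj_2/|j_2|$ a.e., with a fixed sign. There
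$$
|M'|\le|b'|+|b|\,|j_2'|/|j_2|\le C .
$$
Since $|M|\le K|j_2|$, the function $M$ tends to zero at the ends of these components and vanishes outside them. The claim follows.

Write $\simeq$ for equality up to $O(\|f\|\|g\|)$. Applying (2.5) with $m=b$ and $m=M$, together with (2.6) and (F1), we get
$$
\int S(bf')\,g\,|z'|\simeq\int S(f')\,Mg\,z'=\int S\big((Mg)'\big)f\,z'\simeq\int S(g')\,Mf\,z'\simeq\int S(bg')\,f\,|z'| .
$$
The real parts of the first and last integrals are $2\langle Af,g\rangle_t$ and $2\langle f,Ag\rangle_t$. This proves (3.1).

The time derivative of the kernel of $S$ is the kernel of $-S_{z_t}$. So (F1) and (2.3) imply $\|S(t)-S(s)\|\le C|t-s|$. Next, fix $\alpha$. By part 3 of Lemma 2.1, either $j_1j_2$ vanishes for all $t$, or $\log j_1$ and $\log j_2$ are $C$-Lipschitz in $t$. In both cases
$$
|b(\alpha,t)-b(\alpha,s)|\le C|t-s|\,|b(\alpha,s)| .
$$
Thus $\|(A(t)-A(s))f\|\le C|t-s|\,\|b(\cdot,s)f'\|$, and (3.2) follows from (3.11). $\square$

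### 3.3. Two integro-differential inequalities

For $h\ge0$ put
$$
H_h(t)=\|W^+\circ z\|+\|W^-\circ z\|+\|\nabla W\|_h,\qquad E(t)=\|w\|+H_0(t).
$$
By (3.5) and (3.8),
$$
H_0\le H_h\le H_0+C\sqrt h,\qquad E+\|Aw\|\le C,\qquad E(0)\le C\delta. \tag{3.12}
$$

**Lemma 3.3.** *Let $0<h\le e^{-1}$ and $\ell=\ln(1/h)$. Then for $0\le t_0\le t\le T$,*
$$
\|w_t-Aw\|\le C\|w\|+C\sqrt\ell\,(H_h+\delta), \tag{3.13}
$$
$$
H_h(t)\le C\big(E(t_0)+\ell\delta+\sqrt h\big)+C\int_{t_0}^t\big(\|Aw\|+\|w\|+\ell H_h\big)\,ds. \tag{3.14}
$$

**Proof.** We first compute the traces of $Y$. Put $r=|w|+|W^+\circ z|+|W^-\circ z|$. Since $|\Phi^\pm(z)-z_1|\le r$ and $q_1^\pm$ are Lipschitz,
$$
Y^\pm(z)=q_1^\pm(z_1)-q_2^\pm(z_2)+O(r).
$$
By (2.2), the mean of these traces is
$$
\tfrac12(Y^++Y^-)(z)=\overline{w_t}+O(r). \tag{3.15}
$$
Their difference is $j_2-j_1+O(r)$. We have $(j_2-j_1)z_2'=\gamma_2-\gamma_1+j_1w'$. Hence, by (3.7), (3.8) and (3.10),
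$$
g:=(Y^+-Y^-)(z)\,z'=bw'+O(r+\delta). \tag{3.16}
$$

Let $\psi$ be the function equal to $\bar\partial Y$ off the sheet. The chain rule and $\bar\partial q_k=-i\omega_k/2$ give
$$
\psi=(\partial q_1\circ\Phi)\,\bar\partial W+(\bar\partial q_1\circ\Phi)\,\overline{\partial W}-\tfrac i2(\omega_1\circ\Phi-\omega_2).
$$
The last term is $O(\delta)$ and is supported in a fixed disc. The coefficients in the first two terms are $O((1+|x|)^{-2})$. Therefore Lemma 2.3 applies to $\psi$, and
$$
\|(1+|x|)\psi\|_h\le C(H_h+\delta). \tag{3.17}
$$
The distribution $\bar\partial Y$ is the sum of $\psi$ and the measure $\frac i2g\,d\alpha$ on the sheet. Also, $Y\to0$ at infinity. By Liouville's theorem,
$$
Y=\mathcal Kg+\mathcal T\psi. \tag{3.18}
$$
The function $\mathcal T\psi$ is continuous. So (F2) and (3.15) yield
$$
\overline{w_t}=\tfrac12Sg+(\mathcal T\psi)\circ z+O(r).
$$
Now (3.13) follows from (3.16), (F1), (2.7) and (3.17).

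Off the sheet, $\partial Y=\partial\mathcal Kg+\mathcal B\psi$. By (3.8), this implies $\|\partial\mathcal Kg\|_{L^2(\mathbb C)}\le C$. Together with (F3), it gives $\|\partial\mathcal Kg\|_h\le C(\|g\|+\sqrt h)$. Using (3.18), (2.7) and (3.17), and then (3.16) and (3.11), we obtain
$$
\begin{aligned}
\|Y^+\circ z\|+\|Y^-\circ z\|+\|\nabla Y\|_h&\le C\big(\|g\|+\sqrt h+\ell(H_h+\delta)\big)\\
&\le C\big(\|Aw\|+\|w\|+\ell H_h+\ell\delta+\sqrt h\big).
\end{aligned} \tag{3.19}
$$

Finally, $W^\pm\circ X_{2,t}^\pm=X_{1,t}^\pm\circ\Psi-X_{2,t}^\pm$, and so
$$
\partial_t\big(W^\pm\circ X_{2,t}^\pm\big)=\overline{Y^\pm}\circ X_{2,t}^\pm .
$$
Integrate this from $t_0$ to $t$. Take the $L^2$ norm on $\Gamma$, and the weighted $L^2$ norm of the gradient in $\Omega_2^\pm(0)$. The maps $X_{2,t}^\pm$ are uniformly bi-Lipschitz and carry $\Gamma$ onto $\Sigma_2(t)$. Hence they change lengths, areas and the weight $\rho_h$ by bounded factors, independent of $h$. Now (3.19) and (3.12) give (3.14). $\square$

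## 4. The Estimate on a Short Time Interval

All our results follow from the next theorem. Its proof ties the cutoff $h$ to the Carleman parameter $\lambda$.

**Theorem 4.1.** *There is $\tau_1>0$, depending only on $\Gamma,L,R,T$, with the following property. If $0<\tau\le\tau_1$ and $[t_0,t_0+\tau]\subset[0,T]$, then*
$$
\int_{t_0}^{t_0+\tau/2}E(t)^2dt\le C\,(E(t_0)+\delta)^{1/3}. \tag{4.1}
$$

**Proof.** Let $\tau\le\tau_0$ and $\lambda\ge1$. Choose $h=e^{-8\lambda}$, so that $\ell=8\lambda$. Write $H=H_h$ and
$$
\varepsilon=E(t_0)+\delta,\qquad Q=\lambda^3\big(\varepsilon e^{8\lambda}+e^{2\lambda}\big).
$$
Note that $\varepsilon\le C$, and that $\varphi$ decreases from $4\lambda$ to $\lambda$ on $I$. The constants below do not depend on $\tau$ or $\lambda$.

The first term on the right of (3.14) is at most $C(\lambda\varepsilon+e^{-4\lambda})$. Its weighted norm is therefore at most $C(Q/\lambda)^{1/2}$. Applying (3.4) to the integral term, we get
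$$
[\![H]\!]\le C(Q/\lambda)^{1/2}+\frac{C\tau}\lambda\big([\![Aw]\!]+[\![w]\!]\big)+C\tau[\![H]\!].
$$
For small $\tau$ the last term is absorbed, and
$$
\lambda[\![H]\!]^2\le\frac{C\tau^2}\lambda\big([\![Aw]\!]^2+[\![w]\!]^2\big)+CQ. \tag{4.2}
$$
By (3.13) and (4.2),
$$
[\![w_t-Aw]\!]^2\le C[\![w]\!]^2+C\lambda[\![H]\!]^2+CQ\le C[\![w]\!]^2+\frac{C\tau^2}\lambda[\![Aw]\!]^2+CQ .
$$
By (3.12), the boundary terms in (3.3) are at most $CQ/\tau$. Hence Lemmas 3.1 and 3.2 give
$$
\frac\lambda{\tau^2}[\![w]\!]^2+\frac1\lambda[\![Aw]\!]^2\le C[\![w]\!]^2+\frac{C\tau^2}\lambda[\![Aw]\!]^2+\frac{CQ}\tau .
$$
Choose $\tau_1\le\tau_0$ so small that (4.2) holds and $C\tau_1^2\le1/2$. Then the first two terms on the right are absorbed, and the left side is at most $CQ/\tau$. Together with (4.2), this yields $[\![w]\!]^2+[\![H]\!]^2\le CQ$.

We have $E\le\|w\|+H$, and $2\varphi\ge9\lambda/2$ on the first half of $I$. Thus, for every $\lambda\ge1$,
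$$
\int_{t_0}^{t_0+\tau/2}E^2dt\le C\lambda^3\big(\varepsilon e^{7\lambda/2}+e^{-5\lambda/2}\big)\le C\big(\varepsilon e^{4\lambda}+e^{-2\lambda}\big).
$$
If $\varepsilon=0$, let $\lambda\to\infty$. If $0<\varepsilon\le e^{-6}$, take $e^{6\lambda}=1/\varepsilon$. If $\varepsilon>e^{-6}$, then (4.1) follows from $E\le C$. $\square$

## 5. Uniqueness and Hölder Stability

### 5.1. Uniqueness

We first iterate Theorem 4.1. Fix $T'\in(0,T)$, and put $\tau=\min(\tau_1,T-T')$ and $t_0=0$. As long as $t_n\le T'$, estimate (4.1) provides $t_{n+1}\in[t_n+\tau/4,t_n+\tau/2]$ with
$$
E(t_{n+1})^2\le C\tau^{-1}(E(t_n)+\delta)^{1/3}.
$$
We pass $T'$ after at most $4T/\tau+1$ steps. Since $E(0)\le C\delta$, summing (4.1) over these steps gives
$$
\int_0^{T'}E(t)^2dt\le C_1\delta^{\theta_1}, \tag{5.1}
$$
where $C_1>0$ and $\theta_1\in(0,1)$ depend only on $\Gamma,L,R,T,T'$.

**Theorem 5.1** (uniqueness). *Suppose that two piecewise Lipschitz solutions on $[0,T]$ have the same sheet and the same velocity at one time. Then their sheets and velocities coincide on all of $[0,T]$. In particular, the Cauchy Problem has at most one solution.*

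**Proof.** The class of solutions is invariant under time shifts and under the reversal $u(x,t)\mapsto-u(x,-t)$. So we may assume that the solutions agree at $t=0$. Take $\Psi=\mathrm{id}$, so that $\delta=0$.

By (5.1), $E(t)=0$ for a.e. $t\in(0,T)$. For such $t$, the function $W^\pm$ has zero gradient in $\Omega_2^\pm(t)$ and zero boundary values. Hence it vanishes there. Thus $X_{1,t}^\pm=X_{2,t}^\pm$ on $\Omega^\pm(0)$ for a.e. $t$, and by continuity for all $t\in[0,T]$. The sheets therefore coincide, and differentiation in $t$ gives $u_1=u_2$. $\square$

**Remark 5.1.** For analytic data, the solution of [21] is thus the only piecewise Lipschitz solution for as long as it remains analytic. Likewise, a steady sheet cannot start to move within this class, however unstable it is. For periodic sheets these statements follow from Theorem 5.3 below.

### 5.2. Hölder stability

**Theorem 5.2.** *Let $u_1,u_2,\Psi,\delta$ be as in section 3.1, and let $0<T'<T$. There are $C_2>0$ and $\theta\in(0,1)$, depending only on $\Sigma_2(0),L,R,T,T'$, such that*
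$$
|X_{1,t}^\pm(\Psi(a))-X_{2,t}^\pm(a)|\le C_2\delta^\theta,\qquad a\in\overline{\Omega_2^\pm(0)}\cap B_R,\quad 0\le t\le T'. \tag{5.2}
$$
*In particular, the Hausdorff distance between $\Sigma_1(t)$ and $\Sigma_2(t)$ is at most $C_2\delta^\theta$ for $t\le T'$.*

**Proof.** Let $\eta(t)$ be the supremum of the left side of (5.2) over $a$ and both signs. The functions $W^\pm\circ z$ are uniformly bounded and Lipschitz. Hence $\sup_\Gamma|W^\pm\circ z|\le CE^{2/3}$.

The set $\{d<s\}$ has area at most $Cs$ for $s\le1$. So, by (3.8),
$$
\|\nabla W\|_{L^4}^4\le C\|\nabla W\|_{L^2}^2\le C\inf_{0<s\le1}\big(s+E^2/s\big)\le CE .
$$
For $x=X_{2,t}^\pm(a)$ off the sheet, apply Morrey's inequality in the disc with center $x$ and radius $d(x)\le C$. This disc lies in $\Omega_2^\pm(t)$ and touches the sheet. We obtain $\eta\le CE^{1/4}$.

By (5.1), $\int_0^{T'}\eta^8dt\le CC_1\delta^{\theta_1}$. The function $\eta$ is bounded and $2L$-Lipschitz. Therefore $\max_{[0,T']}\eta^9$ is at most a constant times this integral. This gives (5.2) with $\theta=\theta_1/9$. $\square$

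### 5.3. Periodic sheets

The classical Kelvin–Helmholtz problem is posed on the cylinder $\mathbb C/2\pi\mathbb Z$. In Definition 2.1 and section 3.1 we then replace $B_R$ by the strip $\{|x_2|<R\}$. We require that $\Omega^-(t)$ contain the lower end of the cylinder, and allow $\Omega^+(t)$ to contain the upper end. The condition at infinity becomes $u\to0$ as $x_2\to-\infty$, which fixes the frame of reference.

**Theorem 5.3.** *Theorems 5.1 and 5.2 hold on the cylinder.*

**Proof.** The proof of Lemma 2.1 is unchanged. The differences $w$ and $W^\pm$ are defined as complex valued functions by continuation in $t$ from their small initial values.

Pass to the variable $\xi=e^{ix}$, and regard $q_k,W,Y$ as functions of $\xi$. The second sheet becomes a finite union of closed chord-arc curves, parametrized by $Z=e^{iz_2}$. We use $Z$ in place of $z$ in section 2.3 and in the scalar products. The flows are uniformly bi-Lipschitz in $\xi$.

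The functions $q_k$ are holomorphic near $\xi=0$ and $\xi=\infty$, and vanish at $\infty$. Hence $|\nabla_xq_k|$, $|\nabla_xW|$ and $|\nabla_xY|$ are $O(e^{-|x_2|})$. It follows that (3.8), (3.17) and (3.18) hold in the $\xi$-plane, with $\psi=O(|\xi|^{-3})$.

Since $Z'=iZz_2'$, formula (3.16) holds with $\tilde b=iZb$ in place of $b$. We define $A$ using $\tilde b$. The functions $\tilde b$ and $\tilde b|Z'|/Z'=|Z|M$ are Lipschitz on $\Gamma$, and
$$
|\tilde b(\alpha,t)-\tilde b(\alpha,s)|\le C|t-s|\,|\tilde b(\alpha,s)| .
$$
These are the only properties of the coefficient needed for (3.1) and (3.2). The remaining arguments are unchanged. $\square$

## 6. Concluding Remarks

Although the 2-D vortex sheet problem is ill-posed, it is deterministic in both time directions while the velocity stays Lipschitz on each side of the sheet. Under a bound on the Lipschitz norm, the motion depends Hölder continuously on the data. The central step is Theorem 4.1. There the gain $\sqrt\lambda$ of the Carleman estimate compensates for the loss $\sqrt\ell$ caused by vorticity that is only bounded.

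We do not assert existence, which fails for general non-analytic data [13, 23]. The theorems also stop applying once the Lipschitz bound is lost, for example at a curvature singularity.

The proof does not cover three dimensions or fluids of different densities. Property (3.2) rests on the conservation law $jz'=\gamma(\alpha)$. For different densities this law fails. In three dimensions the velocity jump can rotate relative to the material coordinates of the sheet, and the analogue of (3.2) is lost.

## References

[1] S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, *Comm. Pure Appl. Math.* 20 (1967), 207–229.

[2] C. Bardos and D. Lannes, Mathematics for 2d interfaces, arXiv:1005.5329.

[3] A. L. Bukhgeim and M. V. Klibanov, Uniqueness in the large of a class of multidimensional inverse problems, *Soviet Math. Dokl.* 24 (1981), 244–247.

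[4] R. E. Caflisch and O. F. Orellana, Singular solutions and ill-posedness for the evolution of vortex sheets, *SIAM J. Math. Anal.* 20 (1989), 293–307.

[5] R. R. Coifman, A. McIntosh and Y. Meyer, L'intégrale de Cauchy définit un opérateur borné sur $L^2$ pour les courbes lipschitziennes, *Ann. of Math.* 116 (1982), 361–387.

[6] G. David, Opérateurs intégraux singuliers sur certaines courbes du plan complexe, *Ann. Sci. École Norm. Sup.* 17 (1984), 157–189.

[7] G. David and S. Semmes, *Analysis of and on Uniformly Rectifiable Sets*, AMS, 1993.

[8] J.-M. Delort, Existence de nappes de tourbillon en dimension deux, *J. Amer. Math. Soc.* 4 (1991), 553–586.

[9] J. Duchon and R. Robert, Global vortex sheet solutions of Euler equations in the plane, *J. Differential Equations* 73 (1988), 215–224.

[10] D. G. Ebin, Ill-posedness of the Rayleigh–Taylor and Helmholtz problems for incompressible fluids, *Comm. Partial Differential Equations* 13 (1988), 1265–1295.

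[11] D. S. Jerison and C. E. Kenig, Hardy spaces, $A_\infty$, and singular integrals on chord-arc domains, *Math. Scand.* 50 (1982), 221–247.

[12] V. Kamotski and G. Lebeau, On 2D Rayleigh–Taylor instabilities, *Asymptot. Anal.* 42 (2005), 1–27.

[13] G. Lebeau, Régularité du problème de Kelvin–Helmholtz pour l'équation d'Euler 2d, *ESAIM Control Optim. Calc. Var.* 8 (2002), 801–825.

[14] J.-L. Lions and B. Malgrange, Sur l'unicité rétrograde dans les problèmes mixtes paraboliques, *Math. Scand.* 8 (1960), 277–286.

[15] M. C. Lopes Filho, J. Lowengrub, H. J. Nussenzveig Lopes and Y. Zheng, Numerical evidence of nonuniqueness in the evolution of vortex sheets, *ESAIM Math. Model. Numer. Anal.* 40 (2006), 225–237.

[16] M. C. Lopes Filho, H. J. Nussenzveig Lopes and S. Schochet, A criterion for the equivalence of the Birkhoff–Rott and Euler descriptions of vortex sheet evolution, *Trans. Amer. Math. Soc.* 359 (2007), 4125–4142.

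[17] F. Mengual and L. Székelyhidi, Jr., Dissipative Euler flows for vortex sheet initial data without distinguished sign, arXiv:2005.08333.

[18] G. Métivier, Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems, *Invent. Math.* 112 (1993), 217–222.

[19] S. Petermichl and A. Volberg, Heating of the Ahlfors–Beurling operator: weakly quasiregular maps on the plane are quasiregular, *Duke Math. J.* 112 (2002), 281–305.

[20] D. I. Pullin, On similarity flows containing two-branched vortex sheets, in *Mathematical Aspects of Vortex Dynamics*, SIAM, 1989, 97–106.

[21] C. Sulem, P. L. Sulem, C. Bardos and U. Frisch, Finite time analyticity for the two and three dimensional Kelvin–Helmholtz instability, *Comm. Math. Phys.* 80 (1981), 485–516.

[22] L. Székelyhidi, Jr., Weak solutions to the incompressible Euler equations with vortex sheet initial data, *C. R. Math. Acad. Sci. Paris* 349 (2011), 1063–1066.

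[23] S. Wu, Mathematical analysis of vortex sheets, *Comm. Pure Appl. Math.* 59 (2006), 1065–1206.

[24] V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, *Zh. Vychisl. Mat. Mat. Fiz.* 3 (1963), 1032–1066.
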